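\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\uni}{\mathrm{Uni}}
\newcommand{\erg}{\mathrm{Erg}}
\newcommand{\Birth}{\mathrm{Birth}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Grid}{\mathrm{Grid}}
\newcommand{\Dam}{\mathrm{Dam}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Uniqueness versus ergodicity in dimension one]{Uniqueness versus ergodicity for perturbed cellular automata in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
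We construct a one-dimensional cellular automaton whose perturbation by uniform noise has a unique invariant measure and yet is not ergodic. The rates are positive, the range is finite, and the noise level can be any number in $]0,1-\delta]$, with $\delta>0$ fixed in advance. More generally, any finite number of extremal invariant measures can be prescribed. The automaton builds a fault-tolerant hierarchy out of any configuration, and its stationary trajectories are determined by the noise and by a point of an odometer.
\end{abstract}

\maketitle

Let $F$ be a cellular automaton on $\A^\Z$, where $\A$ is a finite alphabet. Its perturbation $F_\epsilon$ applies $F$ and then resamples each cell uniformly, independently with probability $\epsilon$. For $\epsilon>0$ this is a probabilistic cellular automaton with positive rates. It is \emph{ergodic} if one invariant measure attracts every initial measure. Its phase diagram is described by the sets
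\[
\uni(F)=\{\epsilon: F_\epsilon\text{ has a unique invariant measure}\},\qquad
\erg(F)=\{\epsilon: F_\epsilon\text{ is ergodic}\}.
\]
One has $\erg(F)\subset\uni(F)$, and both sets contain a neighborhood of $1$ in $[0,1]$ \cite{MST19}.

Whether uniqueness forces ergodicity is an old question \cite[Problem 3.4.3]{Toom95}. For finite-range particle systems on $\Z$ in continuous time, Mountford proved that it does \cite{Mou95}. In discrete time, Chassaing and Mairesse found a counterexample in which some transition probabilities vanish \cite{CM11}. The examples of Jahnel and K\"ulske \cite{JK15} live in dimension at least three and have infinite range, and their uniqueness is among translation-invariant measures. The case of positive rates and finite range on $\Z$ has remained open. Marsan and Sablik, who determined the sets $\uni(F)$ for continuous maps of the Cantor set, ask whether $\erg(F)\ne\uni(F)$ for some cellular automaton \cite{MS25}. We show that the answer is yes.

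On $\Z$, non-ergodicity with positive rates already requires a counterexample to the positive rates conjecture, which was obtained by G\'acs \cite{Gacs86,Gacs01}; see also \cite{Gray01}. His automaton can be made to oscillate \cite{MZYZ23}. However, his theorems concern chosen initial configurations, whereas uniqueness concerns all of them. As noted in \cite{MST25}, the invariant measures of his automaton are not fully understood. We therefore build a new hierarchy for which they can be classified, and the proof does not use his theorems.

Several ideas do come from G\'acs: self-simulation, the ranking of errors by scale, and simulated cells that need not be aligned. The self-reference with growing scales follows Durand, Romashchenko and Shen \cite{DRS12}. Greedy selection by classes and agreement after one faultless round are standard in distributed computing. What is new is that each level computes correctly on an \emph{irregular} set of space-time points. The levels can then be repaired from the bottom up, with no help from above. They are aligned from the top down in a separate argument.

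Section~\ref{s:err} describes the geometry of the errors and Section~\ref{s:con} defines the automaton. Section~\ref{s:stab} shows that all levels work in every bi-infinite trajectory. Section~\ref{s:inv} shows that a stationary trajectory remembers only the position of the hierarchy. This position lies in an odometer, on which composing with a shift produces a uniquely ergodic rotation. Section~\ref{s:open} shows that the phenomenon survives small changes of the transition probabilities.

\begin{mainthm}
Let $n\ge1$ and $0<\delta<1$. There are a finite alphabet $\A$ and a cellular automaton $F$ on $\A^\Z$ such that, for every $\epsilon\in\,]0,1-\delta]$:
\begin{enumerate}
\item $F_\epsilon$ has exactly $n$ extremal invariant measures;
\item $F_\epsilon$ has periodic orbits of measures with arbitrarily large least periods.
\end{enumerate}
The automaton is one-sided, and the same holds for its action on $\A^\N$. In particular, for $n=1$,
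\[
]0,1-\delta]\subset\uni(F)\setminus\erg(F).
\]
\end{mainthm}

\section{Definitions}

\subsection{Noise and trajectories}
Points of space-time are written $z=(x,t)$. The \emph{noise} is an i.i.d.\ field $\omega$ on $\Z^2$. With probability $\epsilon$ the site $z$ is \emph{hit} and $\omega(z)$ is uniform in $\A$; otherwise $\omega(z)=*$. A \emph{trajectory} of $F$ with noise $\omega$ is a map $\eta:\Z^2\to\A$, with rows $\eta^t$, which equals $\omega$ at the hit sites and satisfies $\eta(x,t)=F(\eta^{t-1})_x$ elsewhere. Every invariant measure of $F_\epsilon$ is the law of $\eta^0$ for a time-stationary random pair $(\eta,\omega)$ in which the noise after time $t$ is independent of $(\eta^s)_{s\le t}$. We write $\sigma$ for the shift, $(\sigma\eta)_x=\eta_{x+1}$.

\subsection{Scales}
Fix $n$ and $\delta$, and set $K=15000$. The construction depends on a large integer $L$. Put
\[
\ell_k=2^{\lfloor L(3/2)^k\rfloor},\qquad d_k=\ell_k^{30},\qquad r_{-1,j}=d_j,\qquad r_{k,j}=2^{(k+1)j}\ell_k^{12}d_j\quad(0\le k\le j).
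\]
Let $a_k$ be the largest power of $2n$ not exceeding $\ell_k^{39}$, and $b_k$ the largest power of $2n+1$ not exceeding $\ell_k^{40}$. The lattices $\Lambda_k=a_k\Z\times b_k\Z$ are nested.

We write $A\ll B$ when $A/B\to0$ as $L\to\infty$, uniformly in the indices. Since $\ell_{k+1}$ is of order $\ell_k^{3/2}$, we have
\begin{gather}
d_k\le r_{k-1,k}\ll a_k\ll b_k,\qquad
2^j\ell_k(r_{k-1,j}+b_k)\ll r_{k,j}\ll\ell_j^{43}\ll d_{j+1}\quad(j\ge k),\label{e:sc1}\\
\ell_kb_{k-1}\ll\ell_k^{28}\ll a_k,\qquad a_kb_{k-1}/a_{k-1}\ll b_k\quad(k\ge1).\label{e:sc2}
\end{gather}
Throughout, $L$ is large enough for the finitely many comparisons of this kind that we use.

Distances are taken in the sup norm, and $B(X,r)$ is the closed $r$-neighborhood of $X$. Coordinates \emph{in $k$-units} are $(x/a_k,t/b_k)$. The sup distance in these coordinates is the \emph{$k$-distance}, with balls $B_k(z,r)$. Two distinct points \emph{overlap} at level $k$ if their $k$-distance is less than $1$. A set with no overlapping pair is \emph{separated}.

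\section{Constraints on the errors}\label{s:err}

\subsection{Ranks}
For a set $E\subset\Z^2$ of errors, put $E_0=E$ and
\[
E_{j+1}=\{e\in E_j:\ d_j<|e-e'|\le d_{j+1}/4\text{ for some }e'\in E_j\}.
\]
These sets increase with $E$. If $e\in E_j\setminus E_{j+1}$, then every point of $E_j$ within $d_{j+1}/4$ of $e$ is in fact within $d_j$ of $e$. A point $z$ is \emph{$k$-clear} if $\dist(z,E_j)>\ell_j^{80}$ for all $j\ge k$.

\begin{lem}\label{l:prob}
Suppose that each event $\{z\in E\}$ has probability at most $\ell_0^{-200}$ and is determined by the values of an i.i.d.\ field on $B(z,\ell_0)$. Then a given point is $k$-clear with probability at least $1-10\ell_k^{-40}$.
\end{lem}

\begin{proof}
The event $\{z\in E_j\}$ depends only on the field in $B(z,d_j/3)$. Hence $p_j=\sup_zP(z\in E_j)$ satisfies $p_{j+1}\le d_{j+1}^2p_j^2$. By induction $p_j\le\ell_j^{-200}$, because $\ell_j^{90-400}\ll\ell_j^{-300}$. A union bound concludes.
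\end{proof}

\subsection{Paths and chains}
The next two lemmas hold for any set $E$.

\begin{lem}\label{l:path}
Let $0<\alpha\le1$. For $j\ge k$, let $\rho_j\ge d_j$ be such that $R_j=2^{j+7}\rho_j/\alpha\le d_{j+1}/100$. Let $y,y'$ be at distance more than $R_j$ from $E_j$ for all $j\ge k$, and joined by a segment with $|dx/dt|\le\alpha/2$. Then they are joined by the graph $x=\gamma(t)$ of an $\alpha$-Lipschitz function which stays at distance more than $\rho_j$ from $E_j$ for all $j\ge k$.
\end{lem}

\begin{proof}
For some $J$, the segment $\gamma_J$ is farther than $3\rho_j$ from $E_j$ for all $j\ge J$. We construct $\gamma_{J-1},\dots,\gamma_k$ so that the graph of $\gamma_j$ is farther than $3\rho_j$ from $E_j$.

Given $\gamma_{j+1}$, choose a maximal family of points $e=(x_e,t_e)\in E_j$ within $3\rho_j$ of its graph and more than $d_j$ apart. None belongs to $E_{j+1}$, so their times differ by more than $d_{j+1}/4-12\rho_j>R_j$. For each of them, add to $\gamma_{j+1}$ a bump equal to $15\rho_j$ on $|t-t_e|\le4\rho_j$, with sides of slope $2^{-j-2}\alpha$. It is supported in $|t-t_e|\le R_j/2$. These supports are disjoint and do not contain the times of $y,y'$. Call the result $\gamma_j$.

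Suppose that $e'\in E_j$ is within $3\rho_j$ of $(\gamma_j(t),t)$. By maximality, $t$ lies in the support of the bump of some $e$. Then $|e-e'|\le R_j$, hence $|e-e'|\le d_j$ and $|t-t_e|\le4\rho_j$. This gives $\gamma_j(t)\ge x_e-10\rho_j+15\rho_j\ge x_{e'}+4\rho_j$, a contradiction.

The added slopes sum to at most $\alpha/2$, and the bumps of ranks below $j$ move the graph by less than $\rho_j$. So $\gamma=\gamma_k$ is suitable.
\end{proof}

\begin{lem}\label{l:chain}
Let $W_k=\bigcup_{j\ge k}B(E_j,3\ell_j^{43})$, and suppose that the origin is $k$-clear for some $k$. Then every sequence in $W_0$ with steps at most $\ell_0^{43}$ is bounded.
\end{lem}

\begin{proof}
We show by induction that such a sequence has diameter at most $\ell_k^{43}$ if it avoids $W_k$. For $k=0$ there is nothing to prove. Suppose that it avoids $W_{k+1}$. To each term in $W_k$ attach a point of $E_k\setminus E_{k+1}$ within $3\ell_k^{43}$. By induction, successive attached points are within $9\ell_k^{43}$ of each other. They are therefore all within $d_k$ of the first one, and the diameter is at most $2d_k+10\ell_k^{43}\le\ell_{k+1}^{43}$.

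For large $k$, the ball of radius $3\ell_k^{43}$ around the first term avoids $W_k$. The sequence cannot leave this ball.
\end{proof}

\section{Realization}\label{s:con}

A \emph{configuration of level $k$} is a map $s:\Z^2\to S_k\cup\{\bot\}$, where $S_k$ is a finite set of states defined below. The points $p$ with $s(p)\ne\bot$ are its \emph{nodes}. The state of a node determines an \emph{offset} $\varphi(p)\in\Z^2\cap([0,a_k[\,\times[0,b_k[)$. The \emph{view} of $q$ is the restriction of $s$ to $q+\mathcal N_k$, in coordinates centered at $q$, where
\[
\mathcal N_k=[-K,K[\,\times[-K-70,-90[\quad\text{in $k$-units}.
\]
We shall define a rule $f_k$ from views to $S_k\cup\{\bot\}$. It decides where nodes are born, and it makes the nodes of level $k$ store pieces of circuits that compute $f_{k+1}$. All definitions commute with every translation of $\Z^2$.

\subsection{Births}
In this subsection all distances are $k$-distances. Let $\Delta_k=(0,Kb_k)$, and let $O=\Lambda_k\cap B_k(0,3)$, a set of $49$ points. A node $p$ \emph{proposes} the points $p+\Delta_k+o$ and $p+\varphi(p)+\Delta_k+o$, for $o\in O$. We call these proposals \emph{plain} and \emph{corrected} respectively. A node is \emph{isolated} if it overlaps no other node.

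Sort the proposals of isolated nodes into $50$ classes. Class $0$ consists of the corrected ones that overlap no other corrected one. Each remaining class consists of the plain ones with a given $o$. Every class is separated. Go through the classes in order, accepting each point that overlaps no previously accepted point. Let $\Birth(s)$ be the set of accepted points.

The set $\Birth(s)$ is separated, and each plain proposal of an isolated node is at distance less than $1$ from it. Whether $q\in\Birth(s)$ depends only on $s$ in the \emph{birth window} $B_k(q-\Delta_k,60)\subset q+\mathcal N_k$.

\begin{lem}\label{l:align}
Let $\theta$ be a coset of $\Lambda_k$. Suppose that $p+\varphi(p)\in\theta$ for every node $p\in B_k(q-\Delta_k,10)$, and that every point of $B_k(q-\Delta_k,2)$ is at distance less than $2$ from an isolated node. Then $q\in\Birth(s)$ if and only if $q\in\theta$.
\end{lem}

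\begin{proof}
Take $y\in\theta$ within $1/2$ of $q$. It is a corrected proposal of an isolated node at distance less than $2$ from $y-\Delta_k$. All corrected proposals within $1$ of $y$ lie in $\theta$, so $y$ is in class $0$ and is accepted. Finally, $q$ either equals $y$ or overlaps it.
\end{proof}

\subsection{Bodies}
Let $k\ge1$, $u=5000a_{k-1}$ and $w=5000b_{k-1}$. Let $t_0$ and $t_1$ be $-(K-12)b_k$ and $85b_k$ rounded down to multiples of $w$. The \emph{body} of level $k$ is the following finite set of \emph{gates}, each with a position in $\Lambda_{k-1}$.
\begin{itemize}
\item The \emph{stem} has a gate at each $(x,t)\in\Lambda_{k-1}$ such that
\[
t_0\le t\le t_1,\qquad\dist(x,[0,\ell_ku])\le\min\big(5a_k,\max(t,0)\,u/w\big).
\]
Its part $t\ge0$ is the \emph{slab}. Its gates of the form $(iu,jw)$, $0\le i\le\ell_k$, are the \emph{tape gates}.
\item For each $0\le i\le\ell_k$ and each sign, a \emph{line} of index $i$ has gates at $(iu\pm ju,t_1+jw)$, for $1\le j\le2Ka_k/u$.
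\end{itemize}
The \emph{height} of a gate is $t/b_k$. Gates of negative height are \emph{lower} and the others are \emph{upper}. By \eqref{e:sc2}, in $k$-units the lower stem is almost a vertical segment and the slab is almost $[-5,5]\times[0,85]$. The lines are almost horizontal, at height $85$.

The \emph{sight} of a position $z$ is $z+[-2u,2u]\times[-2w,-w]$. The \emph{predecessors} of a stem gate are all the stem gates in its sight. Those with $t<t_0+w$ have none and are called \emph{initial}. The predecessor of a line gate is the previous gate on the line, or $(iu,t_1)$ for the first one.

\begin{lem}\label{l:anc}
A stem gate is an iterated predecessor of every stem gate whose height is greater by at least $1$.
\end{lem}

\begin{proof}
The sections of the stem are increasing intervals containing $0$, whose ends move by at most $u$ in time $w$. So we can go from the first gate to the column $x=0$, up this column, and out to the second gate. The horizontal moves take time $O(a_kw/u)\ll b_k$. The vertical move can last any multiple of $b_{k-1}$ that is at least $w$.
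\end{proof}

A \emph{record} of level $k$ consists of an \emph{anchor} $p\in\Z^2$, a gate, and a value. Its position is $p$ plus the position of the gate. A slab gate carries an offset, a line gate carries a bit, and a tape gate carries a cell of a Turing machine $\mathfrak M$.

The machine $\mathfrak M$, chosen in Section~\ref{s:rule}, has one tape and a write-only register of $O(\log\ell_k)$ bits. The head carries the register and copies it to each cell it visits. The input is the description of $\mathfrak M$, the numbers $L,k$, and a view $v$. The machine halts with the code of $f_k(v)$ at the start of the tape. Every cell then holds in its register the offset of $f_k(v)$, or $\bot$ if $f_k(v)=\bot$.

To code the view, cut $\mathcal N_k$ into half-open unit squares called \emph{slots}. Each slot has a word made of a presence bit, a position in the slot and the code of a state. Every word is interpreted as an empty slot or as one node in that slot, and the zero word means empty.

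Given any set $G$ of records, we define the \emph{tentative} records as follows.
\begin{enumerate}
\item An initial gate of the anchor $q$ is tentative if its sight contains a slab record of $G$ whose anchor, with the offset it carries, proposes $q$. The initial tape gates hold the starting configuration of $\mathfrak M$, with zero slot words.
\item Any other gate of $q$ is tentative if $G$ has records with anchor $q$ for all its predecessors. For a slab gate with $t<w$, we also require that the register in its sight is not $\bot$.
\item Below height $-2$, the tape \emph{listens}. The column for bit $i$ of the state in a slot watches the lines of index $i$ whose anchor is in that slot of $q+\mathcal N_k$. The columns for presence and position watch those of index $0$. A tape gate with such a record in its sight takes the bit given by the value, or by the anchor, of this record. Otherwise it copies the tape gate below it.
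\item Between heights $-2$ and $0$, each row of tape gates performs one step of $\mathfrak M$. From height $0$ on, the tape is copied upwards. Slab gates with $t<w$ read their offset in the register, and later ones copy it from a slab predecessor. The lines of index $i$ copy bit $i$ of the top row of the tape.
\end{enumerate}
If $G$ offers several records for one use, we take the first in a fixed translation-invariant order. Malformed values produce no record. Thus each gate of each anchor has at most one tentative record.

Consider a tentative record with anchor $p$, and the tentative records within $(k-1)$-distance $2000$ of it. If it is upper, it is \emph{crowded} when one of them is upper and has an anchor overlapping $p$ at level $k$. If it is lower, it is \emph{crowded} when the lower ones have more than $10^4$ distinct anchors at $k$-distance less than $1$ from $p$.

\begin{defn}
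$\Psi_k(G)$ is the set of tentative records that are not crowded.
\end{defn}

The records of $\Psi_k(G)$ at $z$ depend only on those of $G$ in the \emph{dependence box}
\[
z+[-12000,12000]\times[-12000,-3000]\quad\text{in $(k-1)$-units}.
\]
Whatever $G$ is, at most $M$ records of $\Psi_k(G)$ lie in a ball $B_{k-1}(q,1000)$, where $M$ is an absolute constant. Indeed, their anchors lie in $B_k(q,3K)$. By the crowding rule there are at most $10^4+1$ of them in each half-open square of side one $k$-unit. Each anchor has at most $3\cdot2001^2$ gates in the ball.

\subsection{Majority vote and the rules $f_k$}\label{s:rule}
For $k\ge0$, let $S_k$ be the collection of all sets of at most $M$ records of level $k+1$ located in $B_k(0,1000)$. A node $q$ \emph{holds} the records of its state, translated by $q$. States are coded by words of a fixed length $O(\log\ell_k)$. If $q$ holds slab records, let $p$ be the lexicographically least of their anchors, and define $\varphi(q)$ by $q+\varphi(q)\in p+\Lambda_k$. Otherwise set $\varphi(q)=0$.

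Cut the square $z+[-1000,1000[^2$, in $k$-units, into $400^2$ half-open \emph{districts} of side $5$. A record at $z$ is \emph{confirmed} if more than half of the districts contain a node holding it. Write $\Conf(s)$ for the set of records confirmed in $s$.

\begin{defn}
Let $v$ be the view of $q$. If $q\notin\Birth(v)$, then $f_k(v)=\bot$. Otherwise $f_k(v)$ is the set of records of $\Psi_{k+1}(\Conf(v))$ located in $B_k(q,1000)$.
\end{defn}

All the votes needed here take place in $q+[-14000,14000]\times[-14000,-1000]$, in $k$-units, which is inside the view.

It remains to choose $\mathfrak M$. The definitions above make sense for any machine $\mathfrak M'$, and give rules $f_k^{\mathfrak M'}$. Let $\mathfrak M$ be a machine which, given the description of $\mathfrak M'$, the numbers $L,k$ and a coded view $v$, computes $f_k^{\mathfrak M'}(v)$ in the output format above. It only consults the transition table of $\mathfrak M'$ and never runs $\mathfrak M'$.

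A coded view contains boundedly many records. Every tentative record has the anchor of a confirmed record, or an anchor proposed by one. So only boundedly many records have to be examined, by arithmetic on numbers of $O(\log\ell_k)$ bits. For fixed $\mathfrak M'$, the running time is therefore polynomial in $\log\ell_k$. Now take $\mathfrak M'=\mathfrak M$. For large $L$, the computation uses fewer than $\ell_k$ cells and steps at every level, so it fits between heights $-2$ and $0$.

\subsection{The cellular automaton}\label{s:ca}
Let $\B$ be the set of stacks of $(K+70)b_0$ elements of $S_0\cup\{\bot\}$. Let $H$ be the cellular automaton on $\B^\Z$ in which each cell reads a view from the stacks around it, pushes the value of $f_0$ on its own stack and drops the oldest entry.

To withstand strong noise, let $\A$ consist of $\B^{[-\ell_0,\ell_0]}$ and a number of \emph{blank} symbols. Define $\iota:\B^\Z\to\A^\Z$ by $\iota(\xi)_x=\xi_{[x-\ell_0,x+\ell_0]}$. Define $\pi:\A^\Z\to\B^\Z$ by reading the entry for $x$ in the leftmost non-blank cell of $[x-\ell_0,x+\ell_0]$, with a default value if there is none. Set
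\[
\widetilde F=\iota\circ H\circ\pi,\qquad F=\sigma^m\circ\widetilde F,
\]
where $m=n(2n+1)^i$ is larger than the radius $r_F=Ka_0+2\ell_0$ of $\widetilde F$. Then $F$ is one-sided.

Let $\eta$ be a trajectory of $\widetilde F$, and $\xi^t=\pi(\eta^t)$. Let $E$ be the set of $(x,t)$ such that, in $[x-\ell_0,x+\ell_0]\times\{t\}$, either all sites are hit or some hit writes a non-blank symbol. Outside $E$ we have $\xi(x,t)=H(\xi^{t-1})_x$. For $\epsilon\le1-\delta$,
\[
P(z\in E)\le(1-\delta)^{2\ell_0+1}+(2\ell_0+1)|\B|^{2\ell_0+1}/|\A|\le\tfrac12\ell_0^{-200},
\]
provided $L$, and then the number of blanks, are large enough. So Lemma~\ref{l:prob} applies.

We decode all levels from $\xi$. Let $s_0(z)$ be the top of the stack $\xi(z)$, and put $G_{k+1}=\Conf(s_k)$. For $k\ge1$, declare $p$ a node of $s_k$ if $G_k$ has a record for every stem gate of $p$, and read its state on the top row of the tape. The value $s_k(p)$ depends only on $\xi$ within distance $O(b_k)$ of $p$.

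\section{Self-stabilization}\label{s:stab}

Let $\Grid_k(e,c)$ be the set of points $(x,t)$ with $|x-x_e|\le ca_k$ or $\dist(t-t_e,Kb_k\Z)\le cb_k$. It is invariant under translation by $\Delta_k$. For $Y\subset\R^2$, put
\[
\Dam_k(Y)=\bigcup_{e\in Y}\Grid_k(e,200)\cap B_k(e,4K).
\]
We use the following sets, all of which increase with $E$:
\begin{align*}
Y_k&=\bigcup_{j\ge k}B(E_j,2r_{k-1,j}),& D_k&=\Dam_k(Y_k),\\
T_k&=\bigcup_{e\in E_k}\Grid_k(e,210)\cap B(e,r_{k,k}),& U_k&=\bigcup_{j>k}B(E_j,r_{k,j}).
\end{align*}
By \eqref{e:sc1}, $D_k\subset T_k\cup U_k$. A point of $\R^2$ is \emph{covered} at level $k$ if it is at $k$-distance less than $2$ from a node of $s_k$. Our goal is to prove that the following hold everywhere.
\begin{itemize}
\item[$(\mathrm R_k)$] If $q\notin D_k$, then $s_k(q)=f_k(v)$ for some $v$ that agrees with the view of $q$ outside $D_k$ and on the whole birth window.
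\item[$(\mathrm C_k)$] If $y\notin T_k\cup U_k$, then $y$ is covered at level $k$.
\end{itemize}
Under $(\mathrm R_k)$, the nodes of $s_k$ outside $D_k$ are exactly the points of $\Birth(s_k)$ outside $D_k$.

Property $(\mathrm R_0)$ holds at $q$ as soon as $\xi$ follows $H$ outside $E$ in $B_0(q,2K)$. Indeed, an error alters only the value computed at its site and the stored values of the last $(K+70)b_0$ sites of its column.

The next three lemmas are deterministic and local, and they hold for any set $E$.

\subsection{From records to nodes}

\begin{lem}\label{l:sim}
Let $k\ge1$. Suppose that $G_k$ and $\Psi_k(G_k)$ agree at all positions of $B_k(q,5K)\setminus Y$.
\begin{enumerate}
\item[(a)] If $q\notin\Dam_k(Y)$, then $s_k(q)=f_k(v)$ for some $v$ that agrees with the view of $q$ outside $\Dam_k(Y)$ and on the birth window.
\item[(b)] If $Y$ avoids $B_k(q,5K)$, the records of $G_k$ with anchor $q$ are a fixed function of the view of $q$. There are none if $q$ is not proposed. They fill the lower stem if $q$ is proposed but is not a node, and the whole body if $q$ is a node.
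\end{enumerate}
\end{lem}

\begin{proof}
Distances are $k$-distances, and all anchors considered lie within $K+100$ of $q$. A gate is \emph{present} if $G_k$ has a record for it. An anchor is \emph{intact} if its body avoids $Y$. It is \emph{sound} if it is intact and so are all anchors overlapping it. By the shape of the body, an anchor that is not intact lies in $\Grid_k(e,90)\cap B_k(e,2K+1)$ for some $e\in Y$.

\emph{Step 1: sound anchors send all of their message or none of it.}
By Lemma~\ref{l:anc}, if an intact anchor has a tentative gate of height at least $\tau$, with $\tau\le80$, then all its stem gates of height at most $\tau-1$ are present. It follows that two overlapping intact anchors $p,p'$ cannot both have a tentative gate of height at least $4$. Otherwise both slabs would be present around $p+(0,\frac32b_k)$, and they would crowd each other there.

Let $p$ be sound, with a tentative gate of height at least $7$. Its stem is present up to height $6$. A higher gate could only be crowded by an overlapping anchor with a tentative gate of height at least $4$, which is impossible. By induction on the height, the whole body is present.

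So a sound anchor either has its whole body present and is a node, or has no tentative gate of height at least $7$ and is not a node. In the first case its tape has run $\mathfrak M$ correctly on some view. Its slab then carries $\varphi(p)$ and its lines carry the code of $s_k(p)$. Moreover, sound nodes are isolated.

\emph{Step 2: the right stems are started.}
Let $q\notin\Dam_k(Y)$. Then all anchors within $99$ of $q$ or of $q-\Delta_k$ are sound. If $p$ proposes $q'$, the sights of the initial gates of $q'$ lie inside the slab of $p$, between heights $8$ and $17$. By Step 1, for $q'$ within $2$ of $q$, all initial gates of $q'$ are tentative if a node of $s_k$ proposes $q'$, and none is otherwise. In the latter case $q'$ has no tentative gate at all.

An open ball of radius $5$ contains at most $100$ isolated nodes, each with at most $98$ proposals. Hence no lower gate of an anchor within $1$ of $q$ is crowded. If such an anchor $q'$ is proposed, its whole lower stem is present.

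\emph{Step 3: listening.}
Let $q'$ be such a proposed anchor, and let $p\in q'+\mathcal N_k$ be a sound node. For each index $i$, one of the two lines of index $i$ of $p$ enters the sight of a gate in any given tape column of $q'$. This happens between heights $-K+14$ and $-3$ of $q'$, while the tape is listening. A slot whose anchors are all sound contains at most one node, and its other anchors have no line records. So such a slot is read correctly.

The other slots lie in $\Dam_k(Y)$ and do not meet the birth window of $q'$. Thus the view $v$ recorded by $q'$ is correct outside $\Dam_k(Y)$ and on the birth window.

\emph{Step 4: birth.}
Consequently, an anchor within $1$ of $q$ has tentative upper gates if and only if it belongs to $\Birth(s_k)$. If $q\notin\Birth(s_k)$, it is not a node, and $f_k$ applied to its view gives $\bot$. If $q\in\Birth(s_k)$, no anchor overlapping it has a tentative upper gate, since $\Birth(s_k)$ is separated. Its whole body is then present and $s_k(q)=f_k(v)$. This proves (a). In case (b), all the anchors involved are sound, so the recorded view is the true one and the same steps determine every record.
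\end{proof}

\subsection{From nodes to records}

\begin{lem}\label{l:vote}
Let $z\notin Y_{k+1}$ and $r=r_{k,k}$. If $(\mathrm R_k)$ and $(\mathrm C_k)$ hold in $B(z,10r)$, then $G_{k+1}$ and $\Psi_{k+1}(G_{k+1})$ agree at $z$.
\end{lem}

\begin{proof}
The ball $B(z,10r)$ avoids $U_k$. The points of $E_k$ within $11r$ of $z$ are not in $E_{k+1}$, so they are within $d_k$ of a single point $e$. In the ball, $T_k$ is therefore empty or contained in $\Grid_k(e,211)\cap B(e,r+d_k)$.

Consider positions $z'\in B(z,8r)$. The grid meets at most $86$ rows and $86$ columns of the districts of $z'$, hence fewer than half of the districts. By $(\mathrm C_k)$, each of the other districts contains a node.

Call $z'$ \emph{unanimous} if all nodes of $B_k(z',1000)\setminus T_k$ hold the same set of records at $z'$. In that case, any configuration agreeing with $s_k$ outside $T_k$ on the districts of $z'$ confirms exactly this set at $z'$. In particular it is the set of records of $G_{k+1}$ at $z'$.

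Now let $z'\in B(z,6r)$, and suppose that one of the following holds:
\begin{itemize}
\item every position in the dependence box of $z'$ is unanimous;
\item $T_k$ avoids $B(z,10r)$, or $|z'-e|>2r$, so that $T_k$ avoids the views of the nodes near $z'$.
\end{itemize}
In both cases, $(\mathrm R_k)$ shows that every node of $B_k(z',1000)\setminus T_k$ holds at $z'$ the records of $\Psi_{k+1}(G_{k+1})$. So $z'$ is unanimous and $G_{k+1}=\Psi_{k+1}(G_{k+1})$ at $z'$.

Hence a position of $B(z,6r)$ that is not unanimous lies in $B(e,2r)$, and its dependence box contains another such position, at an earlier time. Starting in $B(z,r)$, this would give an infinite sequence with decreasing times inside $B(e,2r)\subset B(z,5r)$, which is impossible. So all of $B(z,r)$ is unanimous, and the first case applies to $z$.
\end{proof}

\subsection{Filling the gaps}
Put $\alpha_k=a_k/(Kb_k)$. Given a point $o_k$, let $\Gamma_k\subset\Gamma'_k$ be the forward cones with apex $o_k$ defined by $|dx/dt|\le\alpha_k/2$ and $|dx/dt|\le\alpha_k$.

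\begin{lem}\label{l:cover}
Suppose that $o_k$ is $k$-clear, that every point of $B_k(o_k,2K)$ is covered at level $k$, and that $(\mathrm R_k)$ holds within $k$-distance $3$ of $\Gamma'_k$. Then $(\mathrm C_k)$ holds at every $y$ such that $B(y,r_{k,k})\subset\Gamma_k$.
\end{lem}

\begin{proof}
We first describe one step. Let $y_1,y_2\in\Gamma'_k$, with $y_2-y_1-\Delta_k$ horizontal and of length at most $a_k$. Suppose that $B_k(y_1,3)$ and $B_k(y_2,3)$ avoid $D_k$, and that $y_1$ is covered by a node $p$. Then $p$ is isolated, because $\Birth(s_k)$ is separated. It has a plain proposal within $k$-distance $1/2$ of $y_2$. So a point of $\Birth(s_k)$ lies within $3/2$ of $y_2$. This point is a node, and $y_2$ is covered.

We apply Lemma~\ref{l:path} with $\alpha=\alpha_k$ and $\rho_j=2r_{k-1,j}+5Kb_k$. By \eqref{e:sc1} its conditions hold, and $R_j\ll r_{k,j}$. Let $y\in\Gamma_k$ be farther than $R_j$ from $E_j$ for all $j\ge k$. The lemma gives a path from $o_k$ to $y$ in $\Gamma'_k$, at $k$-distance more than $3$ from $D_k$. Sample it at time intervals $Kb_k$, ending at $y$. The earliest sample lies in $B_k(o_k,2K)$, so repeating the step shows that $y$ is covered.

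Now let $y\notin T_k\cup U_k$ with $B(y,r_{k,k})\subset\Gamma_k$. The only remaining case is that $y$ lies within $R_k$ of some $e\in E_k$. Then $e\notin E_{k+1}$ and $y\notin\Grid_k(e,210)$. In $B(y,5R_k)$, the set $D_k$ is contained in $\Grid_k(e,201)$. Consider the points $y-i\Delta_k$, up to the first $i$ with $iKb_k>3R_k$. By invariance of the grid, they are all at $k$-distance more than $3$ from $D_k$. The last one is farther than $R_j$ from $E_j$ for all $j\ge k$, so it is covered. Repeating the step, $y$ is covered.
\end{proof}

\subsection{Recovery from any configuration}

\begin{lem}\label{l:ground}
For each $J$, the automaton $H$ has an error-free space-time diagram $g$ whose nodes of level $k$ are exactly the points of $\Lambda_k$, for all $k\le J$.
\end{lem}

\begin{proof}
Let $s_J$ have the empty state on $\Lambda_J$ and $\bot$ elsewhere. By Lemma~\ref{l:align}, it obeys $f_J$ everywhere. Suppose that $s_k$, with $k\ge1$, obeys $f_k$ everywhere, has node set $\Lambda_k$ and has zero offsets. Let $G$ consist of the full bodies of its nodes, with the values obtained by listening to one another and running $\mathfrak M$. The proposals are exactly the points of $\Lambda_k$, nothing is crowded, and each machine returns the state of its anchor. So $\Psi_k(G)=G$.

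Let $s_{k-1}$ have node set $\Lambda_{k-1}$, each node holding the records of $G$ within $(k-1)$-distance $1000$. Then $\Conf(s_{k-1})=G$. The offsets vanish because $\Lambda_k\subset\Lambda_{k-1}$. By Lemma~\ref{l:align}, $s_{k-1}$ obeys $f_{k-1}$ everywhere, and it decodes to $s_k$. Finally, let $g$ be the diagram of stacks of $s_0$.
\end{proof}

\begin{prop}\label{p:rec}
Let $0<\epsilon\le1-\delta$. For almost every noise, every trajectory of $\widetilde F$ satisfies $(\mathrm R_k)$ and $(\mathrm C_k)$ everywhere, for all $k$.
\end{prop}

\begin{proof}
Fix $J$, and take $g$ from Lemma~\ref{l:ground}. Since $\alpha_k\ll\alpha_{k-1}$, we can choose successively the apexes $o_k=(0,-\tau_k)$, for $k=J,\dots,0$, so that
\[
\tau_k\ge\ell_k^{43}\quad\text{and, if }k\ge1,\quad B(\Gamma'_k,\ell_k^{43})\subset\Gamma_{k-1}.
\]
Let $Q\subset\{t\le0\}$ be a finite box containing the part of $B(\Gamma'_0,2\ell_0^{43})$ with $t\le0$. Put $E^+=E\cap\{t>0\}$. Consider the following event:
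\begin{itemize}
\item the noise writes $\iota(g)$ on $B(Q,\ell_0)\cap\{t\le0\}$;
\item the origin is $0$-clear for $E^+$.
\end{itemize}
The two conditions are independent. The first has positive probability because $\epsilon>0$, and so does the second by Lemma~\ref{l:prob}.

On this event, every trajectory has $\xi=g$ on $Q$. So in $B(\Gamma'_0,\ell_0^{43})$ the diagram $\xi$ follows $H$ outside $E^+$. We work with $E^+$ in place of $E$. Each $o_k$ is $0$-clear, since it is at least as far as the origin from every point of $\{t>0\}$. Near $o_k$ the nodes of level $k$ are those of $g$, so $B_k(o_k,2K)$ is covered.

We claim that, for $k\le J$, $(\mathrm R_k)$ holds within $k$-distance $3$ of $\Gamma'_k$, and $(\mathrm C_k)$ holds at the points $y$ with $B(y,r_{k,k})\subset\Gamma_k$. The first assertion is true for $k=0$. At each level it implies the second by Lemma~\ref{l:cover}. Both together imply the first at level $k+1$, by Lemma~\ref{l:vote} and Lemma~\ref{l:sim}(a) with $Y=Y_{k+1}$. The margin this requires is $O(b_{k+1}+r_{k,k})\ll\ell_{k+1}^{43}$.

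Replacing $E^+$ by $E$ only weakens these properties. By ergodicity of the noise, almost surely the event occurs translated by $(0,-t)$ for arbitrarily large $t$. The translated cones exhaust the plane, and $J$ is arbitrary.
\end{proof}

We shall use the following consequence. Suppose that $\dist(z,E_j)>\ell_j^{43}$ for all $j\ge k$. Then in $B(z,\ell_k^{43}/2)$, the configuration $s_k$ obeys $f_k$ exactly, all points are covered, and each node holds exactly the records of $G_{k+1}$ within $k$-distance $1000$. Moreover, Lemma~\ref{l:sim}(b) applies to all anchors of level $k+1$ in $B_{k+1}(z,10K)$.

\section{Invariant measures}\label{s:inv}

\subsection{The phase of a stationary trajectory}
Let $\Theta=\varprojlim\Z^2/\Lambda_k$. An element of this odometer is a decreasing sequence $\theta=(\theta_k)$ of cosets of the lattices $\Lambda_k$. Put $Z_k=B(0,\ell_k^{41})$.

\begin{defn}
A trajectory of $\widetilde F$ has \emph{phase} $\theta$ if the following holds for all large $k$. The nodes of $s_k$ in $Z_k$ are the points of $\theta_k\cap Z_k$. They hold only slab records that are not tape gates, namely those within $k$-distance $1000$, with offset $0$, of the anchors in $\theta_{k+1}$ whose slab contains the origin.
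\end{defn}

The phase is a measurable function of the trajectory, and it determines $s_k$ on $Z_k$ for large $k$. If $\eta$ has phase $\theta$ and its translate $z\mapsto\eta(z+y)$ has a phase, the latter is $\theta-y$.

\begin{prop}\label{p:phase}
A random trajectory of $\widetilde F$ whose law is invariant under translation by $(m,1)$ almost surely has a phase.
\end{prop}

\begin{proof}
The \emph{frame} of an anchor of level $k$ is the union of its lines, the boundary of its slab, and the rectangle $[0,\ell_ku]\times[t_0,t_1]$ containing its tape, all translated to the anchor. Let $A_k$ be the event that the origin is within $\ell_k^{28}$ of the frame of a point proposed by a node of $s_k$.

A frame is contained in boundedly many bands of width $O(\ell_ku)$, which are horizontal, vertical, or have $|dx/dt|=u/w\ll1$. The direction $(m,1)$ is transverse to all of them. Hence $O(\ell_k^{28})$ points of $\Z(m,1)$ lie within $\ell_k^{28}$ of a given frame.

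If the origin is $k$-clear, the nodes of $s_k$ in $B_k(0,10K)$ are separated. Then only boundedly many frames come near the points $i(m,1)$, $0\le i<a_k/m$. Averaging over these points, we obtain by invariance
\[
P(A_k)\le O(m\ell_k^{28}/a_k)+10\ell_k^{-40}=O(m\ell_k^{-11}).
\]
By the Borel--Cantelli lemma, almost surely, for all large $k$ the origin is $k$-clear and $A_{k+1}$ fails.

Fix such a $k$, and note that $b_k\ll\ell_k^{41}\ll\ell_{k+1}^{28}$. By Lemma~\ref{l:sim}(b), the records of $G_{k+1}$ in $B(0,3\ell_k^{41})$ belong to proposed anchors, whose frames avoid this ball. So they are exactly the slab records of those nodes of $s_{k+1}$ whose slab contains the origin, and none is a tape gate. There is such a node, because $(0,-40b_{k+1})$ is covered at level $k+1$. Let $p_{k+1}$ be the least one, and put $\theta_k=p_{k+1}+\Lambda_k$.

Every node $p$ of $s_k$ in $B(0,2\ell_k^{41})$ then satisfies $p+\varphi(p)\in\theta_k$. By Lemma~\ref{l:align}, the nodes in $Z_k$ are the points of $\theta_k$, and their offsets vanish. The same holds at level $k+1$, and the anchors just considered lie in $Z_{k+1}$. They therefore belong to $\theta_{k+1}$ and have offset $0$. In particular $p_{k+1}\in\theta_{k+1}$, which gives $\theta_{k+1}\subset\theta_k$.
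\end{proof}

\subsection{The phase and the noise determine the trajectory}

\begin{prop}\label{p:det}
For almost every noise, two trajectories $\eta,\eta'$ of $\widetilde F$ with this noise and the same phase $\theta$ are equal.
\end{prop}

\begin{proof}
We may assume that Proposition~\ref{p:rec} applies and that the origin is $k$-clear for some $k$. Let $X_k$ be the set of points at which $s_k$ and $s'_k$ differ, or at which there is a node outside $\theta_k$. For large $k$, $X_k$ avoids $Z_k$.

Suppose that $\dist(z,E_j)>\ell_j^{43}$ for all $j\ge k$, and that $X_{k+1}$ avoids $B_{k+1}(z,10K)$. We claim that $z\notin X_k$. By Lemma~\ref{l:sim}(b), $G_{k+1}$ and $G'_{k+1}$ agree in $B_k(z,3K)$, and their slab records there have anchors in $\theta_{k+1}\subset\theta_k$. Each node $p$ of level $k$ in $B_k(z,2K)$ holds a slab record, because $p-(0,40b_{k+1})$ is covered at level $k+1$. Hence $p+\varphi(p)\in\theta_k$. By Lemma~\ref{l:align}, in both trajectories $z$ is a node exactly when $z\in\theta_k$. It then holds the same records in both. This proves the claim.

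Suppose that some $z\in X_0$ lies outside $\bigcup_jB(E_j,2\ell_j^{43})$. Applying the claim repeatedly, we find points $z_k\in X_k$ with $|z_k-z|\le20Kb_k$. For large $k$ they lie in $Z_k$, a contradiction. So $s_0=s'_0$ outside this union.

Away from $E$, the stacks of $\xi$ are filled with values of $s_0$, and $\eta(z)$ is determined by $\omega(z)$ and by the previous row of $\xi$ near $z$. Therefore $\eta=\eta'$ outside the set $W_0$ of Lemma~\ref{l:chain}.

The noise is the same for both trajectories. So any point where they differ has, in the previous row and within distance $r_F$, another point where they differ. One disagreement would thus give an unbounded sequence in $W_0$ with steps at most $r_F\le\ell_0^{43}$. This contradicts Lemma~\ref{l:chain}.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\mu$ be invariant for $F_\epsilon$, and let $(\eta,\omega)$ be the associated stationary pair. The sheared field $(x,t)\mapsto\eta(x-mt,t)$ is a trajectory of $\widetilde F$ with the sheared noise, which is again i.i.d. The time shift of $\eta$ becomes the translation by $(m,1)$. By Proposition~\ref{p:phase}, there is almost surely a phase $\theta$, and the time shift replaces it by $\theta-(m,1)$.

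Each $\theta_k$ is invariant under a power of the time shift. Approximating it by functions of finitely many rows and shifting, we see that it is almost surely measurable with respect to $(\eta^t)_{t\le s}$, and also to $(\eta^t)_{t\ge s}$, for every $s$. This has two consequences. First, $\theta$ is independent of $\omega$. Second, by the Markov property, $\theta$ is almost surely a function of $\eta^0$.

\emph{The law of $\theta$ determines $\mu$.} If two invariant measures give the same law to $\theta$, they give the same law to $(\theta,\omega)$. Couple the two processes so that $(\theta,\omega)$ is common. By Proposition~\ref{p:det} they coincide almost surely.

\emph{The possible laws.} The law of $\theta$ is invariant under the rotation by $(m,1)$. The map $(x,t)\mapsto x-mt$ identifies
\[
\Z^2/\big(\Lambda_k+\Z(m,1)\big)\quad\text{with}\quad\Z/\gcd(a_k,mb_k)\Z=\Z/n\Z.
\]
So on each $\Z^2/\Lambda_k$ the rotation has $n$ orbits, each of length $a_kb_k/n$, labelled compatibly by $x-mt \bmod n$. An invariant law on $\Theta$ is thus determined by the law of this label.

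Invariant measures exist by compactness. Conditioning one of them on a value of the label gives an invariant measure, since the label is a function of $\eta^0$ that is constant in time. The spatial shifts of this measure give all other values of the label. Hence $\mu\mapsto(\text{law of the label})$ is an affine bijection from the invariant measures onto the probability measures on $\Z/n\Z$. This proves (1).

\emph{Periodic orbits.} For a coset $c$ with $P(\theta_k=c)>0$, let $\mu_c$ be the law of $\eta^0$ given $\theta_k=c$. Since $\theta_k$ is a function of $\eta^0$, these measures are mutually singular and
\[
F_\epsilon\mu_c=\mu_{c-(m,1)}.
\]
They form orbits of least period $a_kb_k/n$. This proves (2), and $F_\epsilon$ is not ergodic.

\emph{The half-line.} The neighborhood of $F$ lies in $[1,\infty[$. So the marginal of $F_\epsilon^t\nu$ on $[-t,\infty[$ depends only on the marginal of $\nu$ on $\N$. Restriction to $\N$ is therefore injective on periodic measures, including invariant ones. Every invariant measure on $\A^\N$ is the restriction of an invariant measure on $\A^\Z$: extend it arbitrarily and take a limit point of the Ces\`aro averages. So (1) and (2) hold on $\A^\N$ as well. \qed

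\section{Stability of the example}\label{s:open}

The conclusion does not depend on the noise being exactly uniform.

\begin{prop}
Let $F$ and $\epsilon$ be as in the Main Theorem. Every probabilistic cellular automaton with the same neighborhood, whose transition probabilities are close enough to those of $F_\epsilon$, satisfies (1) and (2). In particular, uniqueness without ergodicity holds on a nonempty open set of one-dimensional rules with positive rates.
\end{prop}

\begin{proof}
Put $\beta=\ell_0^{-202}$. A local rule whose entries are within $\beta\epsilon/|\A|$ of those of $F_\epsilon$ is a mixture of the rule of $F_\epsilon$, with weight $1-\beta$, and of another local rule, with weight $\beta$. Add to $\omega(z)$ a coin choosing between the two, and a uniform variable for sampling the second. Enlarge $E$ by all sites $(x,t)$ for which the second rule is chosen somewhere in $[x-\ell_0,x+\ell_0]\times\{t\}$.

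Lemma~\ref{l:prob} still applies, and $\xi$ still follows $H$ outside $E$. The noise still writes any finite pattern with positive probability. Finally, $\eta(z)$ is still a function of $\omega(z)$ and of the same part of the previous row, and this function is unchanged outside $E$. These are the only properties of the noise used in Sections~\ref{s:stab} and~\ref{s:inv}.
\end{proof}

The interval $]0,1-\delta]$ cannot be replaced by $]0,1[$, because every cellular automaton is ergodic under sufficiently strong noise \cite{MST19}. The alphabet and the neighborhood used here are very large, and the construction says nothing about rules with few states and nearest-neighbor interactions.

\begin{thebibliography}{99}
\bibitem{CM11} P.~Chassaing and J.~Mairesse, \emph{A non-ergodic probabilistic cellular automaton with a unique invariant measure}, Stochastic Process. Appl. 121 (2011); arXiv:1009.0143.
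\bibitem{DRS12} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.
\bibitem{Gacs86} P.~G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci. 32 (1986), 15--78.
\bibitem{Gacs01} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001), 45--267; revised version arXiv:math/0003117.
\bibitem{Gray01} L.~Gray, \emph{A reader's guide to G\'acs's ``positive rates'' paper}, J. Stat. Phys. 103 (2001), 1--44.
\bibitem{JK15} B.~Jahnel and C.~K\"ulske, \emph{A class of non-ergodic probabilistic cellular automata with unique invariant measure and quasi-periodic orbit}, Stochastic Process. Appl. 125 (2015); arXiv:1404.3314.
\bibitem{MZYZ23} F.~Machado, Q.~Zhuang, N.~Y.~Yao and M.~P.~Zaletel, \emph{Absolutely stable time crystals at finite temperature}, Phys. Rev. Lett. 131 (2023); arXiv:2110.00585.
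\bibitem{MST19} I.~Marcovici, M.~Sablik and S.~Taati, \emph{Ergodicity of some classes of cellular automata subject to noise}, Electron. J. Probab. 24 (2019), no.~41.
\bibitem{MS25} H.~Marsan and M.~Sablik, \emph{Flexibility versus genericity of phase diagrams of perturbed continuous maps on the Cantor set}, arXiv:2508.00461.
\bibitem{MST25} H.~Marsan, M.~Sablik and I.~T\"orm\"a, \emph{A perturbed cellular automaton with two phase transitions for the ergodicity}, arXiv:2507.03485.
\bibitem{Mou95} T.~S.~Mountford, \emph{A coupling of infinite particle systems}, J. Math. Kyoto Univ. 35 (1995), 43--52.
\bibitem{Toom95} A.~Toom, \emph{Cellular automata with errors: problems for students of probability}, in Topics in Contemporary Probability and Its Applications, CRC Press, 1995.
\end{thebibliography}

\end{document}
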